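# Epistemic Priority and Strategic Stability in All Finite Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kohlberg and Mertens (1986) asked which sets of equilibria are singled out by principles of rationality. The existing axiomatic answers assume generic payoffs. I give an answer for all finite games. Call an extension of a game *idle* if it only adds outsiders who never interfere, whatever the original players do, and useless fees that nobody pays. A closed set of equilibria survives forward induction in every idle extension if and only if it survives backward induction in every idle extension, and if and only if it contains a metastable set. If independent games must also be solved independently, the maximal solution concepts can be listed. They are Mertens' stability in characteristic zero, Mertens' stability in each prime characteristic, and one new concept for each Morava K-theory. None of them refines another. All their solutions survive Selective Rationalizability (Catonini, 2017) when epistemic priority goes first to rationality, then to the path, and then to the full equilibrium.

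**Keywords:** Strategic stability, Forward induction, Epistemic priority, Selective Rationalizability, Invariance, Morava K-theory.

## 1 Introduction

Ann can stay $O$ut or enter in one of two ways, $M$ or $B$. If she enters, Bob picks $L$ or $R$ without knowing which way she took.

| | $L$ | $R$ |
|---|---|---|
| $O$ | 2, 2 | 2, 2 |
| $M$ | 1, 1 | 1, 0 |
| $B$ | 0, 0 | 0, 1 |

Ann stays out, and any strategy of Bob completes an equilibrium. His choice depends on how he would explain a surprise. Since $M$ is the cheaper mistake, he may settle on $L$. Indeed, $(O,L)$ is the only proper equilibrium.

Now place the game in a slightly larger world. Ann's choice is delivered by a messenger, who could replace it with $B$. Tampering is fined in proportion to the probability with which it is expected, so in equilibrium it never happens, whatever Ann and Bob do. Yet unexpected tampering costs the messenger almost nothing, while entry costs Ann at least one util. If Bob gives priority to the belief in rationality, he blames the messenger and plays $R$. Another messenger leads him to $L$, and messengers whose incentives depend on Bob's strategy make him mix. The only closed prediction that is safe in all these worlds is the whole segment of equilibria, which is the stable set of Mertens [19, 20].

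Is this a coincidence? Catonini [5] finds, in an example, that ranking theories by epistemic priority reproduces the verdict of strategic stability, but he does not attempt a characterization. The question goes back to Kohlberg and Mertens [17], who wanted to derive stability from principles of rationality.

Govindan and Wilson have gone furthest. For generic two-player games, they derive forward induction from invariance and sequential equilibrium [13], and they axiomatize stability [14]. For generic games with any number of players, they show in [15] that solutions must contain stable sets if they contain quasi-perfect equilibria and are invariant to irrelevant strategies and players. Their results for arbitrary payoffs [11, 12] instead assume robustness to a whole class of perturbations.

Genericity is a serious restriction. It excludes cheap talk, voting and repeated games, where different histories yield the same payoffs. Without it, even the target is unclear, because Mertens' definition depends on the choice of a characteristic.

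In Section 3, I define *idle extensions*, which generalize the messenger's world, and an equilibrium version of epistemic priority to rationality.

In Section 4, I state two theorems that hold for all finite games. Theorem 1 identifies the predictions that survive in all idle extensions. Forward and backward induction give the same answer: the sets that contain a metastable set [12]. Theorem 2 adds the requirement that independent games be solved independently, and finds all the maximal solution concepts. Mertens' concepts are among them, but his list is incomplete. The full list is indexed by the "prime fields" of stable homotopy theory [16].

My backward induction axiom is that of [15], and, as there, the conclusion is that solutions *contain* stable sets. My invariance axiom has the same motivation as theirs and is satisfied by Mertens' stability. However, it is formulated differently, and I do not claim that either version implies the other.

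In Section 5, I return to Selective Rationalizability. I show that every solution survives, in every dynamic game, the kind of epistemic priority ordering proposed in [5]. All proofs are in the Appendix.

## 2 Preliminaries

Fix a finite game $G$. I use the following notation:

- $I$ is the set of players, $S_i$ and $u_i$ are the pure strategies and the payoff function of $i$, and $\Sigma$ is the set of mixed profiles;
- $D$ is the disjoint union of the $S_i$, and $d$ is its cardinality;
- $|y|$ is the sum of the coordinates of a nonnegative vector $y$;
- $\ell(s|\sigma):=\max_{s'\in S_i}u_i(s',\sigma_{-i})-u_i(s,\sigma_{-i})$ is the *loss* from $s\in S_i$;
- $T_\varepsilon:=\{\eta\in\mathbb R_+^D:|\eta_i|\le\varepsilon\text{ for all }i\}$, for $0<\varepsilon\le 1/2$, is a set of *trembles*.

If players intend $x\in\Sigma$ and tremble according to $\eta$, then $i$ plays
$$\sigma_i(\eta,x):=\eta_i+(1-|\eta_i|)x_i .$$
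Call $x$ an *$\eta$-equilibrium* if each $x_i$ is a best reply to $\sigma_{-i}(\eta,x)$. Neighborhoods in $\Sigma$ are always compact and semialgebraic. For a neighborhood $U$, let
$$X(U,\varepsilon):=\{(\eta,x)\in T_\varepsilon\times U: x\text{ is an }\eta\text{-equilibrium}\},$$
and let $\pi(U,\varepsilon):X(U,\varepsilon)\to T_\varepsilon$ be the projection.

Stability asks that such a projection be nontrivial in some cohomology theory. Let $\mathbb S$ denote stable cohomotopy, and let
$$\mathcal F:=\{H\mathbb Q\}\cup\{K(p,n):p\text{ prime},\ 1\le n\le\infty\}.$$
Here $H\mathbb Q$ and $K(p,\infty):=H\mathbb F_p$ are ordinary cohomology with rational and mod $p$ coefficients. For finite $n$, $K(p,n)$ is the Morava K-theory of height $n$ at $p$. The few facts I need about these theories are stated in the Appendix.

Let $E\in\mathcal F\cup\{\mathbb S\}$. Say that $E$ *detects* a pointed map to the sphere $S^k$ if the generator of $\widetilde E^k(S^k)$ has nonzero pull-back. So $\mathbb S$ detects exactly the maps that are not stably null-homotopic.

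Let $\pi$ be a continuous semialgebraic map from a compact semialgebraic set $X$ to a convex polytope $T$. Say that $\pi$ is *$E$-essential* if $E$ detects the *quotient map* $X/\pi^{-1}(\partial T)\to T/\partial T$.

**Definition 1.** Consider the closed semialgebraic sets $Y\subseteq X(\Sigma,1/2)$ such that, for all small $\varepsilon$, the part of $Y$ over $T_\varepsilon$ projects $E$-essentially to $T_\varepsilon$, and the part over the interior of $T_\varepsilon$ is connected and dense in it. A set is *$E$-stable* if it is a Hausdorff limit of sets of the form $\{x:(0,x)\in Y\}$.

For $H\mathbb Q$ and $H\mathbb F_p$, this is Mertens' definition of stability in characteristic $0$ and $p$. For $\mathbb S$, the condition on the projection is the one by which Govindan and Wilson [12] characterize metastability, so I call $\mathbb S$-stable sets *metastable*. Every $E$-stable set is metastable, is connected, and consists of perfect equilibria.

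Let $\varphi_E(G)$ be the collection of closed sets of Nash equilibria that contain an $E$-stable set.

**Proposition 1.** *A closed set $C$ of Nash equilibria belongs to $\varphi_E(G)$ if and only if, for every neighborhood $U$ of $C$, $\pi(U,\varepsilon)$ is $E$-essential for some $\varepsilon$, and then for all smaller $\varepsilon$.*

## 3 Priority to rationality and idle extensions

Consider the nested theories "nobody forgoes more than $c$ in expected payoff". A player who gives priority to rationality, when surprised, retreats along this scale no further than she must, whoever the culprit turns out to be. This is a quantitative version of the best rationalization principle (Battigalli [2]). The next definition imposes it on orders of magnitude only.

**Definition 2.** A profile $\sigma^*$ is a *priority equilibrium* if there are a constant $\kappa\ge1$, numbers $\lambda_t\to0$, and completely mixed profiles $\sigma^t\to\sigma^*$ such that, for all $a,b\in D$,
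$$\ell(b|\sigma^t)>\kappa\,\ell(a|\sigma^t)\ \Longrightarrow\ \sigma^t(b)\le\lambda_t\,\sigma^t(a).$$

The strategies $a$ and $b$ may belong to different players. Thanks to $\kappa$, utility units do not matter. Taking for $a$ a best reply shows that, for large $t$, the strategies used in $\sigma^*$ are best replies to $\sigma^t$. The notion is a weak form of the extended properness of Milgrom and Mollner [21].

For backward induction I follow [15]. A finite tree with perfect recall *represents* $G$ if its plans of action can be mapped onto the $S_i$, player by player, preserving everybody's payoffs. A behavior profile $b$ is *quasi-perfect* (van Damme [23]) if it is a limit of completely mixed profiles $b^t$ such that every action used by $b_i$ begins an optimal continuation against every $b^t_{-i}$. I identify $b$ with the mixed profile it induces in $G$.

**Definition 3.** An *extension* $\bar G$ of $G$ is a finite game whose players are the members of $I$ (the *insiders*) and some *outsiders*, with the following structure.

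1. Insider $i$ chooses $s_i\in S_i$. She may also have the option to pay a fee $c_i\ge0$, which depends only on the outsiders' actions.
2. Each insider has her own *messenger*, an outsider who either passes or replaces her choice with an element of $S_i$.
3. Insider $i$ receives $u_i$ of the resulting profile, minus the fee if she chose to pay it.

Outsiders' payoffs are arbitrary.

Call a mixed profile of $\bar G$ *settled* if all outsiders play best replies and no insider pays, with positive probability, a fee of positive expected value.

**Definition 4.** An extension is *idle* if for every $\sigma\in\Sigma$, equilibrium or not, there is exactly one settled profile in which the insiders' choices are distributed as $\sigma$, and in this profile all messengers pass and no insider chooses to pay. This profile is the *lift* of $\sigma$.

The lift has a closed graph, so it is continuous. It maps the Nash equilibria of $G$ bijectively onto those of $\bar G$. I write $\bar C$ for the lift of a set $C$. Note that an idle extension imposes no perturbation on $G$: even when insiders make mistakes, rational outsiders leave their choices alone.

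## 4 Axioms and characterization theorems

**Theorem 1.** *Let $C$ be a closed set of Nash equilibria of any finite game. The following are equivalent.*

*(a) $C$ contains a metastable set.*

*(b) In every idle extension, $\bar C$ contains a priority equilibrium.*

*(c) In every idle extension, $\bar C$ contains a quasi-perfect equilibrium of every tree that represents the extension.*

*In (b), it suffices to consider extensions without fees.*

In generic extensive-form games, metastable outcomes and Mertens' stable outcomes coincide [12]. For those games, Theorem 1 therefore selects the same outcomes as [15].

A *solution concept* $\varphi$ assigns to every finite game a nonempty collection of closed sets of Nash equilibria, its *solutions*. Write $\varphi\subseteq\varphi'$ if $\varphi(G)\subseteq\varphi'(G)$ for all $G$. Let $G\times G'$ be the game in which two disjoint groups of players play $G$ and $G'$. Consider the following axioms.

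- **Forward induction.** Every solution contains a priority equilibrium.
- **Backward induction.** Every solution contains a quasi-perfect equilibrium of every tree that represents the game.
- **Invariance.** The lift of a solution to an idle extension contains a solution.
- **Independence.** The product of a solution of $G$ and a solution of $G'$ contains a solution of $G\times G'$.

Independence is a weak form of Mertens' decomposition property.

**Theorem 2.**

*(a) For every $E\in\mathcal F$, $\varphi_E$ is a solution concept that satisfies all four axioms.*

*(b) Suppose that $\varphi$ satisfies Invariance, Independence, and either Forward or Backward induction. Then $\varphi\subseteq\varphi_E$ for some $E\in\mathcal F$, the same for all games.*

*(c) If $E,E'\in\mathcal F$ are distinct, then $\varphi_E\not\subseteq\varphi_{E'}$. Moreover, for every prime $p$ and finite $n$, some game has a component of Nash equilibria that contains a $K(p,n)$-stable set, but no Mertens stable set of any characteristic.*

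*Hence the maximal solution concepts that satisfy the axioms are exactly the $\varphi_E$ with $E\in\mathcal F$.*

The concept that selects only the $E$-stable sets satisfies the axioms too. So, asking that solutions be connected and admissible does not eliminate the new concepts. Neither do the other requirements of Kohlberg and Mertens, as the next result shows.

**Proposition 2.** *Let $E\in\mathcal F\cup\{\mathbb S\}$.*

*(i) The set of all Nash equilibria belongs to $\varphi_E(G)$.*

*(ii) Every $C\in\varphi_E(G)$ contains a priority equilibrium that is proper, and is quasi-perfect in every tree that represents $G$.*

*(iii) For an idle extension, $C\in\varphi_E(G)$ if and only if $\bar C\in\varphi_E(\bar G)$.*

*(iv) If $G'$ adds mixed strategies of $G$ as pure strategies, then $\varphi_E(G)$ consists of the images in $\Sigma$ of the members of $\varphi_E(G')$.*

*(v) Let $C\in\varphi_E(G)$, and let $s$ be weakly dominated or an inferior reply to all of $C$. Then $\{x\in C:x(s)=0\}$ belongs to $\varphi_E$ in the game without $s$.*

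The new concepts are invisible in small games. By fact H3 in the Appendix, $K(p,n)$-stability coincides with Mertens' stability in characteristic $p$ whenever $d<p^n$.

The main step of the proofs runs as follows. If $C$ contains no metastable set, one can prescribe, as a function of play, a direction of trembles that no perturbed equilibrium near $C$ realizes. I turn this prescription into an excess demand function for the messengers. Walras' law keeps them idle in equilibrium. Either induction axiom makes the insiders' own mistakes negligible next to the messengers' trembles, to any desired polynomial order. Then the messengers' market must almost clear, which is impossible near $C$. The Łojasiewicz inequality does here the work that genericity does elsewhere. Finally, products of games correspond to smash products of maps, and the nilpotence theorem says which maps survive all such products.

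## 5 Stable sets and epistemic priority orderings

Let $G$ be the normal form of a finite dynamic game with perfect recall and no chance moves. For an information set $h$ of player $i$, let $S_i(h)$ and $S_{-i}(h)$ be the strategies of $i$ and the profiles of her opponents that allow $h$.

A conditional probability system (CPS) $\mu_i$ assigns to each such $h$ a distribution $\mu_i(\cdot|h)$ on $S_{-i}(h)$, subject to the chain rule. It *strongly believes* $Y_{-i}$ if $\mu_i(Y_{-i}|h)=1$ whenever $Y_{-i}$ meets $S_{-i}(h)$ (Battigalli and Siniscalchi [3]). The set $\rho(\mu_i)$ of *sequential best replies* consists of the strategies that are optimal in $S_i(h)$ against $\mu_i(\cdot|h)$ at every $h$ they allow. Write $\rho(\mu):=\times_i\rho(\mu_i)$. A completely mixed $\sigma$ induces a profile of CPS's $\mu^\sigma$ by conditioning.

A *theory* $\Delta=\times_i\Delta_i$ is a product of sets of CPS's. Fix theories $\Delta^0\supseteq\Delta^1\supseteq\dots\supseteq\Delta^r$, in decreasing order of priority, with $\Delta^0$ unrestricted.

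**Definition 5 (Selective Rationalizability, after [5]).** Start from the set of all strategy profiles and run stages $l=0,\dots,r$. A step of stage $l$ retains $s_i$ if $s_i\in\rho(\mu_i)$ for some $\mu_i\in\Delta^l_i$ that strongly believes the opponents' part of every set obtained so far. A stage ends when a step removes nothing.

In [5], strong belief applies to each opponent separately. The theorem below also holds for that version when deviators are observable, that is, when each $S_{-i}(h)$ is a product set.

Say that a theory *admits* $C$ if it contains every limit of $\mu^{\sigma^t}$ along completely mixed sequences $\sigma^t$ that converge to a point of $C$. For instance, if all equilibria in $C$ induce the same path, the theory that the opponents will follow this path admits $C$.

**Theorem 3.** *Let $C$ contain a metastable set, and let $\Delta^0,\dots,\Delta^r$ admit $C$. There are completely mixed profiles $\sigma^t\to\sigma^*\in C$, with $\mu^{\sigma^t}\to\mu^*$, such that Selective Rationalizability for $(\Delta^0,\dots,\Delta^r,\{\mu^*\})$ yields exactly $\rho(\mu^*)$. This set contains the support of $\sigma^*$.*

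Thus the path of a stable set can always be sustained by threats that survive all orders of reasoning about rationality, about the path, and about the threats themselves. By Theorem 1, this forward induction property already follows from Backward induction and Invariance.

## 6 Appendix

### Published results used

From real algebraic geometry [4], I use triangulation and the following facts.

**R1** (Hardt; Theorem 9.3.2). A continuous semialgebraic real function is semialgebraically trivial over some interval $(0,\varepsilon]$, compatibly with any given finite family of semialgebraic subsets.

**R2** (Theorem 2.7.2). An open semialgebraic set is a finite union of finite intersections of sets $\{P>0\}$, with $P$ polynomial.

**R3** (Łojasiewicz; Corollary 2.6.7). Let $f,g$ be continuous semialgebraic functions on a compact semialgebraic set. If $g$ vanishes wherever $f$ does, then $|g|^m\le c|f|$ for some integer $m$ and constant $c$.

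From homotopy theory, I use the following facts.

**H1** (Freudenthal). If $Y$ is a finite complex of dimension at most $2k-2$, homotopy classes of maps $Y\to S^k$ correspond bijectively to $\mathbb S^k(Y)$.

**H2** (see [16]). Each $E\in\mathcal F$ is a ring spectrum whose coefficients form a graded field. For $K(p,n)$ with $n$ finite, this field is $\mathbb F_p[v^{\pm1}]$, with $v$ of degree $2(p^n-1)$. On finite complexes, $E$ has a Künneth isomorphism, and its cohomology is dual to its homology.

**H3.** If $2(p^n-1)$ exceeds both $k$ and the dimension of a finite complex $F$, then $K(p,n)$ and $H\mathbb F_p$ detect the same maps $F\to S^k$. (By H2, the Atiyah–Hirzebruch spectral sequence has no differentials and only one term in degree $k$.)

**H4** (Nilpotence; [9] and [16, Theorem 3]). A map from a finite spectrum to a $p$-local spectrum has a null smash power if it is zero in rational homology and in $K(p,n)$-homology for all $1\le n\le\infty$.

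**H5** (Periodicity; [22] and [16, Theorem 9]). For each $p$ and $1\le n<\infty$, there is a finite spectrum $F_{p,n}$ such that the members of $\mathcal F$ that do not vanish on it are exactly the $K(p,m)$ with $n\le m\le\infty$. Some map from a suspension of $F_{p,n}$ to $F_{p,n}$ is an isomorphism in $K(p,n)$ and zero in every other member of $\mathcal F$.

### Essential maps

Fix $E$ and omit it. Arguments of the following kind appear in Mertens [19, 20] and Dold [10].

**Lemma 1.**

*(a) If $\pi'\circ g$ is essential, so is $\pi'$.*

*(b) An essential map to $T$ remains essential over any polytope $T'\subseteq T$ of the same dimension.*

*(c) The quotient map of $\pi\times\pi'$ is the smash product of the two quotient maps. In particular, $\pi$ is essential if and only if its product with the identity of a polytope is.*

*(d) (Slicing.) Let $(\pi_1,\pi_2):X\to T_1\times T_2$ be essential and $\theta:X\to T_1$ continuous. Then $Z:=\{\pi_1=\theta\}$ is nonempty. If $\theta$ is semialgebraic, $\pi_2:Z\to T_2$ is essential. Here $T_2$ may be a point.*

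**Proof.** Parts (a) and (c) are immediate. For (b), compose the quotient map with the homotopy equivalence $T/\partial T\to T'/\partial T'$. The result factors through the quotient map over $T'$.

For (d), let $A_j:=\pi_j^{-1}(\partial T_j)$, and let $e_j\in E^*(X,A_j)$ be the pull-back of the generator. By hypothesis, $e_1e_2\ne0$. Suppose that $Z$ is empty, or that $\theta$ is semialgebraic and $\pi_2|_Z$ is inessential.

Triangulate $X$ compatibly with $A_1,A_2,Z$. Let $N$ be a regular neighborhood of $Z$, and $N'$ the closure of its complement. The pair $(N,N\cap A_2)$ deformation retracts onto $(Z,Z\cap A_2)$. So $e_2$ vanishes on it, and comes from $E^*(X,A_2\cup N)$.

Move $\theta$ slightly toward an interior point $c$ of $T_1$. This gives an interior-valued map $\theta'$ with $\pi_1-\theta'\neq0$ on $A_1\cup N'$. As maps from $(X,A_1)$ to $(\mathbb R^k,\mathbb R^k\setminus0)$, where $k=\dim T_1$, $\pi_1-c$ and $\pi_1-\theta'$ are linearly homotopic. So $e_1$ comes from $E^*(X,A_1\cup N')$. Then $e_1e_2$ comes from $E^*(X,X)=0$, a contradiction. $\blacksquare$

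**Lemma 2.** *Fix $U$. For all small $\varepsilon$, the quotient map of $\pi(U,\varepsilon)$ is the same map $f_U$, up to homeomorphisms and homotopy.*

**Proof.** Apply R1 to $\nu(\eta):=\max_i|\eta_i|$ on $X(U,1/2)$, compatibly with the sets $\{\eta_s=0\}$ and $\{|\eta_i|=\nu\}$. This identifies $\{0<\nu\le\varepsilon_0\}$ with a product $L\times(0,\varepsilon_0]$. For $\varepsilon\le\varepsilon_0$, rescaling the second factor identifies $X(U,\varepsilon)$ with $X(U,\varepsilon_0)$ away from $\eta=0$, and it matches the preimages of corresponding facets. So it induces a homeomorphism of the quotients. After rescaling $T_\varepsilon$, the linear homotopy between the two projections respects all facets, and tends uniformly to $0$ as $\eta\to0$. Hence it descends to the quotients. $\blacksquare$

**Proof of Proposition 1.** Passing to smaller $\varepsilon$ is Lemma 1(b). If $C$ contains a stable set, each neighborhood $U$ of $C$ is a neighborhood of $\{x:(0,x)\in Y\}$ for some $Y$ as in Definition 1. For small $\varepsilon$, the part of $Y$ over $T_\varepsilon$ lies in $X(U,\varepsilon)$, and Lemma 1(a) applies.

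Conversely, let $\pi(U,\varepsilon)$ be essential, with $\varepsilon\le\varepsilon_0$. The part of $X(U,\varepsilon)$ over the interior of $T_\varepsilon$ has finitely many components. The domain of the quotient map is the wedge of their one-point compactifications. So the closure $Y$ of some component is essential. By Lemma 1(b) and the product structure in Lemma 2, $Y$ satisfies Definition 1. Thus $U$ contains a stable set. Let $U$ shrink to $C$ and take a Hausdorff limit. $\blacksquare$

By Lemma 1(b), the $T_\varepsilon$ in Proposition 1 can be replaced with any polytopes that form a neighborhood base of $0$ in $\mathbb R^D_+$.

### Proof of Proposition 2

A point $\omega$ of a polytope maximizes $\langle v,\cdot\rangle$ on it if and only if $\omega$ is the point of the polytope nearest to $\omega+v$. So best-reply conditions can be imposed by slicing.

*(i)* Slice the identity of $T_\varepsilon\times\Sigma$ by the best-reply conditions. This shows that $\pi(\Sigma,\varepsilon)$ is essential. If $U$ is a neighborhood of all Nash equilibria, then $X(U,\varepsilon)=X(\Sigma,\varepsilon)$ for small $\varepsilon$.

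*(ii)* I adapt the argument for properness in [17, 19]. Let $\pi(U,\varepsilon)$ be essential. For small $\lambda$, the convex hull $P$ of the permutations of $(\lambda,\dots,\lambda^d)$ lies in $T_\varepsilon$. Let $\ell$ be the vector of losses against $\sigma:=\sigma(\eta,x)$, and let $\theta(\eta,x)$ be the point of $P$ nearest to $\eta-\ell$. By Lemma 1(d), at some $(\eta,x)$ the tremble $\eta$ minimizes $\langle\ell,\cdot\rangle$ on $P$.

If $\ell_b>\ell_a$, every minimizing vertex $\eta'$ has $\eta'_b\le\lambda\eta'_a$, and $x(b)=0$. Hence $\sigma(b)=\eta_b\le\lambda\sigma(a)$. Let $U$ shrink to $C$ and $\lambda\to0$. A limit point is a proper priority equilibrium in $C$. Splitting probabilities evenly among duplicates preserves properness, and a proper equilibrium of the normal form of a tree is induced by a quasi-perfect equilibrium [23].

*(iii)* Let $C\in\varphi_E(G)$, and let $\bar U$ be a neighborhood of $\bar C$. Choose a neighborhood $U$ of $C$ whose lift lies in the interior of $\bar U$, and choose $\varepsilon$ with $\pi(U,\varepsilon)$ essential.

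Let $\Omega$ be the polytope whose points list the outsiders' mixed strategies and the insiders' probabilities of paying. Given $x\in U$ and $\omega\in\Omega$, let $\bar x$ be the corresponding profile of $\bar G$, where each insider decides about the fee independently of her choice. For a tremble $\xi$ of $\bar G$, consider the condition:

$(*)$ against $\sigma(\xi,\bar x)$, the outsiders' strategies and the fee decisions in $\omega$ are optimal.

Let $y_i\in\mathbb R_+^{S_i}$ list the replacement probabilities of $i$'s messenger under $\sigma(\xi,\bar x)$. Let $\xi'_i$ be the marginal of $\xi_i$ on $S_i$, and put $\theta_i:=y_i+(1-|y_i|)\xi_i'$. The profile of $G$ that is finally executed is $\sigma(\theta,x)$.

At $\xi=0$, $(*)$ says that $\bar x$ is the lift of $x$, so $\theta=0$. By compactness, there is $\delta$ such that $(*)$ implies $\bar x\in\bar U$ and $\theta\in T_\varepsilon$ for all trembles $\xi\in\bar T_\delta$ of $\bar G$. The map
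$$X(U,\varepsilon)\times\Omega\times\bar T_\delta\to T_\varepsilon\times\Omega\times\bar T_\delta$$
is essential. Slice it by $(*)$, and then by $\eta=\theta$. The remaining set projects essentially to $\bar T_\delta$. On this set $x$ is a best reply to the executed profile, so $\bar x$ is a $\xi$-equilibrium in $\bar U$. Lemma 1(a) gives $\bar C\in\varphi_E(\bar G)$.

Conversely, let $\bar C\in\varphi_E(\bar G)$. Given $U$, let $\bar U$ consist of the profiles whose marginal in $\Sigma$ lies in $U$. Over a small cube of trembles, slice by setting to zero all trembles except those on the insiders' strategies without fee. On the slice, $\sigma(\xi,\bar x)$ is settled, so the messengers pass. Thus the marginal of $\bar x$ is a $\xi$-equilibrium of $G$, and Lemma 1(a) applies.

*(iv)* Let $m$ be the natural linear map from the profiles and trembles of $G'$ to those of $G$. Then $x'$ is an $\eta'$-equilibrium if and only if $mx'$ is an $m\eta'$-equilibrium. Slicing $X(U,\varepsilon)\times T'_\delta$ by $\eta=m\eta'$ shows that each $C\in\varphi_E(G)$, seen as a set of profiles of $G'$, lies in $\varphi_E(G')$. For the converse, slice by setting the trembles on the new strategies to zero, and apply $m$.

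*(v)* For small $U$ and $\varepsilon$, $x(s)=0$ whenever $(\eta,x)\in X(U,\varepsilon)$ and $\eta\gg0$. So restricting to $x(s)=0$ does not change the quotient map. Over a small cube, slice by $\eta_s=0$. The slice consists of perturbed equilibria of the smaller game that lie in $U$. Let $U$ shrink to $C$. $\blacksquare$

### Polynomial payoffs

I use a standard device (compare [7, 8, 18, 24]). Let $v$ be the probability that a given player picks a strategy in a given set. Add a *copier* and a *checker*, each of whom is either active or passive. Let $\alpha$ and $\beta$ be their probabilities of being active. Being passive pays $0$. Being active pays $2\beta-1$ to the copier and $1+v-3\alpha$ to the checker. These are multilinear payoffs.

If $3\alpha<1+v$, best replies give $\beta=1$ and then $\alpha=1$, which is absurd. The case $3\alpha>1+v$ is symmetric. So the pair has a unique equilibrium, with $\beta=1/2$ and $3\alpha-1=v$. The same holds for the actual probabilities under small trembles. Also, $3\alpha-1=v$ in any profile where the checker is indifferent. In all these cases I call the copy *exact*.

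Now take a polynomial in finitely many such variables. Add enough pairs, and replace each monomial with a product of terms $3\cdot\mathbf 1[\text{copier is active}]-1$ over distinct copiers. When copies are exact, the resulting payoff has the polynomial as its expected value. So I may let an action "pay" any polynomial in the players' probabilities, including the probabilities of the player who takes it.

### Proof of Theorem 1

By Proposition 2(ii) and (iii), (a) implies (b) and (c). Suppose that (a) fails. I construct one idle extension in which both (b) and (c) fail. By Proposition 1, $C$ has a neighborhood $U$ such that no $\pi(U,\varepsilon)$ is $\mathbb S$-essential.

**Step 1: a cover.** Let $D'$ be $D$ with five extra indices. For $y\in\mathbb R_+^{D'}$, let $y_D$ be its restriction to $D$. Put
$$W:=\{(y,x):0<|y|\le\varepsilon,\ x\in U\text{ is a }y_D\text{-equilibrium}\}.$$
By R1, choose $\varepsilon\le1/2$ such that $|y|$ is trivial on $W$, compatibly with the sets $\{y_k=0\}$. I claim that there are relatively open semialgebraic sets $O_k\subseteq W$, $k\in D'$, with
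$$\bigcup_kO_k=W,\qquad\bigcap_kO_k=\emptyset,\qquad W\cap\{y_k=0\}\subseteq O_k.\tag{1}$$

By triviality, it suffices to construct them on the fiber $W'$ where $|y|=\varepsilon$. Let $\pi$ project $W'$ to the simplex $T:=\{y\ge0:|y|=\varepsilon\}$, and let $A:=\pi^{-1}(\partial T)$. After dropping one extra coordinate, $T$ contains $T_\delta\times[0,\delta]^4$ for small $\delta$. Over this polytope, $\pi$ is the product of $\pi(U,\delta)$ with an identity. By Lemma 1(b) and (c), $\pi$ is not $\mathbb S$-essential.

So the class of $\pi|_A:A\to\partial T\cong S^{d+3}$ has zero coboundary, and it extends to a class in $\mathbb S^{d+3}(W')$. Since $\dim W'\le2d+3\le2(d+3)-2$, H1 and the homotopy extension property give a continuous $h:W'\to\partial T$ that equals $\pi$ on $A$.

Let $\gamma:=\varepsilon/(2d+10)$. Choose polynomials $\hat h_k$ with $|\hat h_k-h_k|<\gamma$ on $W'$, and put $O_k:=\{\hat h_k<\gamma\}$. Then $O_k\supseteq\{h_k=0\}$, which gives the first and third properties in (1). A point in all the $O_k$ would have $|h|<2\gamma(d+5)=\varepsilon$, which is impossible.

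**Step 2: an excess demand function.** By R2, write $O_k=W\cap\bigcup_a\bigcap_b\{P_{kab}(y,x)>0\}$. For each triple $j=(k,a,b)$, introduce a variable $w_j\in[0,1]$. Define
$$g_k(w):=\sum_a\prod_bw_{kab},\qquad Q(y,w):=\langle y,y\rangle\,g-\langle g,y\rangle\,y .$$
Walras' law holds identically:
$$\langle y,Q\rangle=0.\tag{2}$$
On the compact set of triples $(y,x,w)$ with $|y|\le\varepsilon$ and $x\in U$, define
$$R:=\sum_{s\in D}x(s)\,\ell(s|\sigma(y_D,x))+\sum_j\big[(1-w_j)(P_j-w_j)^++w_j(w_j-P_j)^+\big].$$

Suppose that $R=0$ and $y\ne0$. Then $(y,x)\in W$, and each $w_j$ is the point of $[0,1]$ nearest to $P_j$. So $g_k>0$ exactly when $(y,x)\in O_k$. By (1), $g$ is nonzero, it has a zero coordinate, and it is positive wherever $y$ is zero. Hence $g$ and $y$ are not proportional, and $\langle g,Q\rangle>0$ by the Cauchy–Schwarz inequality. Since $g\ge0$, some $Q_k$ is positive.

Thus $R+\max_kQ_k^+$ vanishes only where $y=0$. By R3, there are $m\ge1$ and $c$ with
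$$|y|^m\le c\,\big(R+\max_kQ_k^+\big).\tag{3}$$

**Step 3: the extension.** Let $x$ be the distribution of the insiders' choices. Besides copiers and checkers, the outsiders are the following. Each has a passive action (for a messenger, passing) that pays $0$.

- The messengers, and five players with one active action each. Their non-passive actions are indexed by $D'$ and have probabilities $y$. Action $k$ pays $Q_k(y,w)-|y|^{m+1}+z$.
- A *gate* for each $j$, active with probability $w_j$. Being active pays $P_j(y,x)-w_j$.
- A *collector*, active with probability $z$. Being active pays $q-z$.

Each insider and each gate may also choose to pay a fee, equal to $1$ if the collector is active and to $0$ otherwise. The variable $q$ is the sum of their probabilities of paying. In the version without fees, omit these options and set $q=0$.

This extension is idle. Fix $x$ and consider a settled profile. Copies are exact. If $q>0$, the collector's optimality gives $z>0$, and then nobody pays, a contradiction. So $q=0$, and hence $z=0$. Every action $k$ with $y_k>0$ must pay at least $0$. By (2),
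$$0\le\sum_ky_k\big(Q_k-|y|^{m+1}\big)=-|y|^{m+2},$$
so $y=0$. Finally, $w_j$ must be the point of $[0,1]$ nearest to $P_j(0,x)$. Conversely, these values form a settled profile, because $Q=0$ at $y=0$.

Represent the extension by the following tree, which uses the tentative choices of [11, 13]. Players move in turn and do not observe each other. An insider or a gate first names an action $a$. She then either confirms $a$ without paying, or pays and picks any action she likes. Everybody else moves once.

**Step 4: the contradiction.** Suppose that $\bar C$ contains a priority equilibrium, or a quasi-perfect equilibrium of this tree. Let $\bar\sigma^t$ be the completely mixed profiles of $\bar G$ given by the definition. I take $t$ large and omit it. Then $x\in U$, $0<|y|\le\varepsilon$, and $|y|\to0$.

In both cases, the players who move once use, in the limit, only best replies to $\bar\sigma$. So the checkers are indifferent, and copies are exact. Moreover, the passive actions of the collector and of the owners of the actions in $D'$ are best replies. That is,
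$$q\le z,\qquad Q_k+z\le|y|^{m+1}\ \text{ for all }k.$$
Multiply the last inequality by $y_k$, sum over $k$, and use (2). This gives the first inequality in
$$z\le|y|^{m+1},\qquad\max_kQ_k^+\le|y|^{m+1},\tag{4}$$
and the second holds because $z\ge0$.

Let $\bar\ell$ denote losses in $\bar G$ against $\bar\sigma$. I claim that, for every pure strategy $b$ of an insider or a gate,
$$\bar\sigma(b)\,\bar\ell(b)=O(z).\tag{5}$$

For a priority equilibrium, compare $b$ with the collector's active action, which has probability $z$ and loss $z-q\le z$. Either $\bar\ell(b)\le\kappa z$, or $\bar\sigma(b)\le z$. Losses are bounded, so (5) follows. This argument does not use fees.

For a quasi-perfect equilibrium, the strategies that pay the fee have probability at most $q\le z$. It remains to consider a strategy $b$ that plays some $a$ without paying and has $\bar\ell(b)>z$. Paying and picking a best action has loss exactly $z$. So confirming $a$ is not optimal, and it has probability $0$ in the limit. Hence, for large $t$, after naming $a$ the player is less likely to confirm than to pay. Thus $\bar\sigma(b)\le q\le z$, and (5) follows.

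An insider's strategy that chooses $s\in S_i$ has loss at least $(1-|y_i|)\,\ell(s|\sigma(y_D,x))$, and $|y_i|\le1/2$. A gate loses at least $(P_j-w_j)^+$ when passive and at least $(w_j-P_j)^+$ when active. So (5) gives $R=O(z)$. By (3) and (4), $|y|^m=O(|y|^{m+1})$. This contradicts $0<|y|\to0$. $\blacksquare$

### Proof of Theorem 2

The first lemma combines the nilpotence theorem with the compactness of the space of primes of the stable homotopy category (see Balmer [1]).

**Lemma 3.** *Let $\mathcal M$ be a family of pointed maps from finite complexes to spheres. Suppose that no finite smash product of its members, with repetitions allowed, is stably null. Then a single $E\in\mathcal F$ detects all members of $\mathcal M$.*

**Proof.** Let $V(f)\subseteq\mathcal F$ be the set of theories that detect $f$. By H2, $V(f\wedge g)=V(f)\cap V(g)$.

Suppose that $V(f)=\emptyset$. Since $f$ is rationally trivial, its stable class has finite order, and it vanishes at the primes that do not divide the order. At the finitely many other primes, a common smash power vanishes by H4. That power is zero at every prime, so it is stably null. Hence the sets $V(f)$, $f\in\mathcal M$, have the finite intersection property.

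For each $p$, make the $K(p,n)$ a convergent sequence with limit $H\mathbb F_p$. Topologize $\mathcal F$ as the one-point compactification of the disjoint union of these sequences, with $H\mathbb Q$ as the added point. By compactness, it suffices to show that each $V(f)$ is closed.

If $H\mathbb F_p\notin V(f)$, then $K(p,n)\notin V(f)$ for all large $n$, by H3. If $H\mathbb Q\notin V(f)$, the integral cohomology class of $f$ is torsion, so $H\mathbb F_p\notin V(f)$ for all large $p$. By H3 again, for all large $p$ no $K(p,n)$ belongs to $V(f)$. So the complement of $V(f)$ is open. $\blacksquare$

**Lemma 4.** *For every pointed map $f:F\to S^k$ from a finite complex, $k\ge1$, some game has a component $C$ of Nash equilibria such that, for every $E$, $C$ contains an $E$-stable set if and only if $E$ detects $f$.*

**Proof.** Up to homotopy, $f$ is a simplicial map to the boundary of the standard simplex $\Lambda\subset\mathbb R^{k+2}$. Realize the cone $Y$ over $F$ as a subcomplex of the standard simplex of some $\mathbb R^r$. Let $g$ be the linear map that extends $f$ and sends the apex to the barycenter of $\Lambda$. The quotient map of $g:Y\to\Lambda$ is the suspension of $f$.

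Write $v^2:=(v_j^2)_j$, and let $\hat Y:=\{v\in\mathbb R^r:v^2\in Y\}$. This set is a suspension of a nonempty set, so it is connected. It is the zero set of
$$\psi_0(v):=\Big(\sum_jv_j^2-1\Big)^2+\sum_J\prod_{j\in J}v_j^2,$$
where $J$ ranges over the sets of vertices that do not span a face of $Y$. The map $v\mapsto v^2$ has a section, given by nonnegative square roots. By Lemma 1(a), used in both directions, $v\mapsto g(v^2)$ is $E$-essential on $\hat Y$ exactly when $E$ detects $f$.

In the game, one player has a strictly dominant strategy and $k+2$ other strategies, whose probabilities form a vector $\tau$. There are $r$ binary players, and the $j$-th is active with probability $(2+v_j)/4$. For each of them, being passive pays $0$ and being active pays, through copiers and checkers,
$$\psi:=\psi_0(v)+\big\|\tau-|\tau|\,g(v^2)\big\|^2 .$$

In an $\eta$-equilibrium with $\eta$ small, copies are exact, and $\tau$ equals the corresponding part of $\eta$. Moreover, either $\psi=0$ or all $r$ players intend to be active. Conversely, every $v$ with $\psi=0$ gives an $\eta$-equilibrium. So the Nash equilibria form a component $C\cong\hat Y$ and one isolated point.

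For a neighborhood $U$ of $C$ that excludes this point, and for small trembles, the perturbed equilibria in $U$ are parametrized by
$$\{(\eta,v):v\in\hat Y,\ \tau=|\tau|\,g(v^2)\}.$$
Consider the product of $\{\tau\ge0:|\tau|\le\delta\}$ with a small cube of the other trembles. Over its interior, use $\tau/|\tau|$, $|\tau|$ and the other trembles as coordinates. The projection is then the product of $v\mapsto g(v^2)$ with an identity. So its quotient map is an iterated suspension of the quotient map of $v\mapsto g(v^2)$. Proposition 1 completes the proof. $\blacksquare$

*Part (a).* Existence and the first three axioms are Proposition 2(i)–(iii). In a product of games,
$$\pi(U\times U',\varepsilon)=\pi(U,\varepsilon)\times\pi(U',\varepsilon),\tag{6}$$
and every neighborhood of $C\times C'$ contains a product of neighborhoods. Independence follows from Lemma 1(c) and the Künneth isomorphism.

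*Part (b).* By Invariance and the induction axiom, every solution satisfies (b) or (c) of Theorem 1. So it contains a metastable set. Let $\mathcal M$ consist of the maps $f_U$ of Lemma 2, where $U$ ranges over the neighborhoods of all solutions of all games.

Take finitely many such $U$, with repetitions allowed. By Independence, their product is a neighborhood of a solution of the product game. By Proposition 1 and (6), the smash product of the $f_U$ is not stably null. Lemma 3 gives one $E\in\mathcal F$ that detects every $f_U$. By Proposition 1, $\varphi\subseteq\varphi_E$.

*Part (c).* A map from a finite spectrum to a sphere is represented, after suspension, by a map of finite complexes. By Lemma 4, it suffices to find such a map that is detected by $E$ and not by $E'$. A map $F'\to F$ of finite spectra has an adjoint $F'\wedge F^\vee\to S^0$, where $F^\vee$ is the Spanier–Whitehead dual of $F$. By H2, a member of $\mathcal F$ detects the adjoint exactly when the original map is nonzero in its homology.

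- If $E=K(p,n)$ with $n$ finite, take the adjoint of the self-map in H5. No other member of $\mathcal F$ detects it. This also proves the second assertion of (c).
- If $E=H\mathbb F_p$, take the adjoint of the identity of $F_{p,n}$, with $n$ so large that $E'$ vanishes on $F_{p,n}$.
- If $E=H\mathbb Q$, then $E'=K(p,n)$ for some $p$ and $n\le\infty$. Take a self-map of a sphere of degree $p$. $\blacksquare$

### Proof of Theorem 3

Let $S^0\supseteq\dots\supseteq S^L$ be the product sets obtained in stages $0,\dots,r$, where $S^0$ is the set of all profiles. For $s\in S_i$, let $e(s)$ be the number of indices $m$ with $s\notin S_i^m$.

For a profile of CPS's $\mu$, let $g(s,\mu)$ be the largest conditional loss from $s$ over the information sets of $i$ that $s$ allows, and $0$ if there are none. This function is continuous in $\mu$, is bounded by some $b>0$, and vanishes exactly when $s\in\rho(\mu_i)$. Put $\gamma_0:=0$ and $\gamma_{e+1}:=\#I\cdot(\gamma_e+b)$.

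Fix a neighborhood $U$ of $C$. For small $\lambda$, the projection is $\mathbb S$-essential over the cube $[\lambda\exp(-(\gamma_L+b)/\lambda),\lambda]^D$, by Proposition 1 and Lemma 1(b). By Lemma 1(d), there is an $\eta$-equilibrium $x\in U$ such that, with $\sigma:=\sigma(\eta,x)$,
$$\eta_s=\lambda\exp\Big(-\frac{\gamma_{e(s)}+g(s,\mu^\sigma)}{\lambda}\Big)\quad\text{for all }s\in D .$$
Let $U$ shrink to $C$ and $\lambda\to0$. Along a subsequence, $\sigma\to\sigma^*\in C$, $\mu^\sigma\to\mu^*$, and the *orders* $o(s):=\lim(-\lambda\log\sigma(s))\ge0$ exist. Since the theories admit $C$, they all contain $\mu^*$.

By perfect recall, a best reply to a completely mixed $\sigma$ is a sequential best reply to $\mu^\sigma$. So if $s\notin\rho(\mu_i^*)$, then eventually $x(s)=0$ and $\sigma(s)=\eta_s$. Hence $\rho(\mu^*)$ contains the support of $\sigma^*$, and
$$o(s)\le\gamma_{e(s)}+g(s,\mu^*),\quad\text{with equality if }s\notin\rho(\mu^*_i).\tag{7}$$
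The order of a profile is the sum of the orders of its strategies. A profile of larger order is infinitely less likely than one of smaller order.

I show by induction on $m$ that $\rho(\mu^*)\subseteq S^m$ and that each $\mu_i^*$ strongly believes $S^m_{-i}$. The inclusion is trivial for $m=0$. For $m>0$, it follows from Definition 5 and from strong belief in the earlier sets.

Given the inclusion, (7) shows that a strategy outside $S_j^m$ has order at least $\gamma_{L-m+1}$. A profile in $S^m_{-i}$ has order at most $(\#I-1)(\gamma_{L-m}+b)$, which is smaller. So $\mu_i^*(S^m_{-i}|h)=1$ whenever $S^m_{-i}$ meets $S_{-i}(h)$. This completes the induction.

In particular, the strategies in $\rho(\mu^*)$ have $e(s)=0$. By (7), they have order $0$, and all other strategies have positive order. So each $\mu_i^*$ also strongly believes the opponents' part of $\rho(\mu^*)$. The last stage therefore yields $\rho(\mu^*)$ and stops.

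With observable deviators, the marginal of $\mu_i^\sigma(\cdot|h)$ on $S_j$ is $\sigma_j(\cdot|S_j(h))$. The same comparisons of orders then give strong belief for each opponent separately. $\blacksquare$
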